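# Loop equations of arbitrary order determine edge and cusp statistics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Products of random matrices obey loop equations of order higher than two, which are normally used to generate $1/N$ expansions. We show that such equations also determine local eigenvalue statistics. Suppose that the mixed moments of an ensemble satisfy a closed loop equation of any order, for any $\beta>0$, along with two mild side conditions. At smooth simple ramification points of the spectral curve, the eigenvalues then converge to the Airy$_\beta$ process. At cubic ones, they converge to a process that depends only on $\beta$ and one real parameter, and which is the Pearcey process when $\beta=2$. No eigenvalue density, local law or comparison ensemble is assumed. The key step is to show that the cubic microscopic loop equation has exactly one solution. We apply the result to Wishart and Hermitised products of any fixed number of real, complex, quaternionic or general-$\beta$ Gaussian matrices.

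# 1 Introduction

In [17], Rahman derived loop equations of orders three and four for the antisymmetrised and Hermitised Laguerre ensembles, and used them to compute the first terms of the genus expansion. The local statistics of matrix products reviewed in that work come from a different source, namely determinantal formulae. The theme of this paper is that the recursions already contain the local statistics at soft edges and cusps, whether or not the ensemble is exactly solvable.

## 1.1 Quantities of interest

Fix $\beta>0$ and write $\kappa=\beta/2$. For a function $w$ and $J=(z_1,\ldots,z_n)$, let $U^w_n(J)=w(z_1)\cdots w(z_n)$, with $U_0^w=1$. If $w$ is random, we write $U=\langle U^w\rangle$. For eigenvalues $\lambda_1,\ldots,\lambda_N$ we take $w(x)=\sum_i(x-\lambda_i)^{-1}$, so that the $U_n$ are the unconnected correlators.

**Definition 1.1.** A *rooted sequence* is a sequence $\varphi=(\varphi_n)_{n\ge0}$ of holomorphic functions $\varphi_n(x;J)$ that are symmetric in $J$. Functions of the root $x$ act on it by multiplication. The *loop operator* is $D=\mathsf a+(1-\kappa^{-1})\partial_x+\kappa^{-1}\mathsf c$, where
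$$(\mathsf a\varphi)_n(x;J)=\varphi_{n+1}(x;x,J),\qquad 
(\mathsf c\varphi)_n(x;J)=\sum_{i=1}^n\frac{\partial}{\partial z_i}\frac{\varphi_{n-1}(x;J\setminus z_i)-\varphi_{n-1}(z_i;J\setminus z_i)}{x-z_i}.$$
We regard $U$ as a rooted sequence that does not depend on $x$.

**Definition 1.2.** Let $Q_N$ be real linear combinations of a fixed finite set of words in the non-commuting letters $x,x^{-1},y$, with coefficients that converge as $N\to\infty$. Let $\bar Q_N$ be the commutative image of $Q_N$, and let $Q=\lim\bar Q_N$. A sequence of random vectors $\lambda\in\mathbb R^N$ with finite moments has the *closed loop equation* $Q_N$ if:

- **(L1)** for every $n$, each coefficient of the Laurent expansion of $(Q_N(x,D/N)U^w)_n$ at $x=z_1=\cdots=z_n=\infty$ has mean zero;
- **(L2)** $\langle\max_i|\lambda_i|^N\rangle\le K^N$ for a constant $K\ge1$;
- **(L3)** the *spectral curve* $Q(x,y)=0$ has exactly one branch $y_{\rm ph}$ that is holomorphic near infinity with $xy_{\rm ph}(x)\to1$.

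Condition (L1) is simply a system of linear recursions on the mixed moments. We will see in §4.2 that $y_{\rm ph}$ is the Stieltjes transform of the limiting eigenvalue distribution.

**Example 1.1.** The Gaussian $\beta$ ensemble with weight $e^{-\kappa N\lambda^2/2}$ has $Q_N=y^2-xy+1$. The global scaled Hermitised Laguerre ensemble has $Q_N=(yxy)^2-xy+1$. Its $n=0$ component is the first equation of the hierarchy in [17, Prop. 4.5].

## 1.2 Main results

Let $\mathcal S$ be the set of holomorphic functions $w$ on $\mathbb C\setminus\mathbb R$ such that $w(\bar x)=\overline{w(x)}$ and $\operatorname{Im}w(x)\le0$ for $\operatorname{Im}x>0$. Give it the locally uniform topology. Stieltjes inversion attaches a measure on $\mathbb R$ to each $w\in\mathcal S$, and convergence in $\mathcal S$ implies vague convergence of these measures. A random $w\in\mathcal S$ is *admissible* if $w(\mathrm i)$ has finite moments of all orders.

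**Theorem 1.1.** *Let $\beta>0$, $r\in\{2,3\}$ and $\tau\in\mathbb R$, with $\tau=0$ if $r=2$.*

*(i) There is exactly one admissible law on $\mathcal S$ for which*
$$(D^r-\tau D-x)\,U=0.\tag{1.1}$$
*Its measure is a point process $\mathcal P_{\beta,r,\tau}$. For $r=2$ this is the Airy$_\beta$ process. For $r=3$ and $\beta=2$ it is the Pearcey process with parameter $\tau$, normalised as in [12].*

*(ii) If a sequence of admissible $w_N$ makes every component of the left-hand side of (1.1) tend to zero pointwise, then $w_N$ converges in distribution to this law.*

We call $(x_0,y_0)\in\mathbb R^2$ a *ramification point of order $r$* if $y_{\rm ph}(x_0+\mathrm i\eta)\to y_0$ as $\eta\downarrow0$ and, at $(x_0,y_0)$,
$$\partial_xQ\neq0,\qquad \partial_y^jQ=0\quad(0\le j<r),\qquad g:=-\frac{\partial_y^rQ}{r!\,\partial_xQ}>0.$$
We require $x_0\ne0$ if the letter $x^{-1}$ occurs. Locally, the curve is $x-x_0\approx g(y-y_0)^r$. Thus $r=2$ is a right soft edge and $r=3$ is a cusp. Left edges are covered by the reflection $\lambda\mapsto-\lambda$.

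By the implicit function theorem, the equations $\bar Q_N=\partial_y^{r-1}\bar Q_N=0$ have a real solution $(x_N,y_N)\to(x_0,y_0)$. Set
$$\ell=g^{1/(r+1)}N^{-r/(r+1)},\qquad \tau_N=\sqrt{N/g}\;\frac{\partial_y\bar Q_N}{\partial_x\bar Q_N}(x_N,y_N).$$
Note that $\tau_N=0$ when $r=2$.

**Theorem 1.2.** *Let $\beta>0$. Consider ensembles with a closed loop equation of any order whose spectral curve has a ramification point of order $r\in\{2,3\}$, and suppose that $\tau_N\to\tau\in\mathbb R$. Then $\sum_i\delta_{(\lambda_i-x_N)/\ell}$ converges in distribution to $\mathcal P_{\beta,r,\tau}$ in the vague topology.*

For our application, let $G_j$ be independent $N_{j-1}\times N_j$ Ginibre matrices with density proportional to $e^{-\operatorname{Tr}G^\dagger G}$. Let $N_m=N$, assume that each $N_j/N$ converges, and put
$$X=(\kappa N)^{-m}\,G_m^\dagger\cdots G_1^\dagger\,A\,G_1\cdots G_m.\tag{1.2}$$
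The eigenvalues of $X$ are defined for general $\beta$ in §5.2. We allow two choices of $A$:

- $A$ is deterministic, with a fixed number of distinct eigenvalues $a_l$ of either sign and of multiplicities $M_l$, where $a_l$ and $M_l/N$ converge;
- $A$ is an independent Gaussian $\beta$ ensemble of size $N_0$ with weight $e^{-\kappa N\lambda^2/2}$. This is the Hermitised product.

**Theorem 1.3.** *For every $\beta>0$ and every $m$, the ensembles (1.2) have closed loop equations, so Theorem 1.2 applies at each of their ramification points of order $2$ or $3$ with $x_0\neq0$. In particular, for the Hermitised product with $N_j-N$ bounded, the points*
$$\frac{2(m+1)^{1/3}}{(2m+1)x_0}\,N^{2/3}(\lambda_i-x_0),\qquad x_0=\frac{(2m+2)^{m+1}}{(2m+1)^{m+1/2}},$$
*converge to the Airy$_\beta$ process.*

## 1.3 Relation to earlier work

Bourgade and Huang [3] showed that the quadratic microscopic loop equations characterise the Sine$_\beta$ and Airy$_\beta$ processes for rational $\beta$. The rationality assumption was removed in [21]. The case $r=2$ of Theorem 1.1 is therefore essentially known, and we include it because our proof covers it at no extra cost. What is new is the cubic case, together with the passage from moment recursions of arbitrary order to local statistics in Theorem 1.2.

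The principle that a singularity of the spectral curve fixes the scaling limit is familiar, at the level of formal series, from topological recursion [2]. Cusp universality for Wigner-type matrices with $\beta=1,2$ was proved by comparison methods in [7], [9]. Soft edge limits are known for products of complex [14] and real [22] Ginibre matrices. For the complex Hermitised product, the Airy limit was stated without proof in [11].

We borrow three ideas. The operator $D$ is a form of the Nazarov–Sklyanin operator [15], or Dunkl operator at infinity [19]. It underlies the work of Chapuy and Dołęga [5] and the higher order constraints of [6], to which Proposition 5.1 is closely related. Moment bounds were obtained from quadratic loop equations by Bourgade, Mody and Pain [4]. Finally, our uniqueness proof ends with Watson's uniqueness principle for asymptotic series [20].

## 1.4 Outline of the paper

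Section 2 collects properties of $D$. In Section 3, we show that two solutions of (1.1) are exponentially close in a wide sector, and hence equal. Section 4 proves Theorem 1.2 and Theorem 1.1(ii). Section 5 treats matrix products, which also supply the existence and identification statements of Theorem 1.1(i).

Throughout, $C$ and $c$ are positive constants that may change from line to line, and $\|\cdot\|_p$ is the $L^p$ norm of a random variable.

# 2 The Loop Operator

**Lemma 2.1.** *For holomorphic $f$, let $(S_f\varphi)_n(x;J)=\sum_{I\subseteq J}\varphi_{\#I}(x;I)\prod_{z\in J\setminus I}f(z)$. Then $S_f$ commutes with functions of $x$, and*
$$S_fU^w=U^{w+f},\qquad DS_f=S_f(D+f).$$
*Moreover, the substitution $x=x_*+\ell\xi$ in all variables, combined with $\varphi_n\mapsto\ell^n\varphi_n$, turns $D$ into $\ell^{-1}D$ and $w$ into $\ell w(x_*+\ell\xi)$.*

*Proof.* Both $\partial_x$ and $\mathsf c$ commute with $S_f$. The new variable created by $\mathsf a$ either lies in $I$ or does not, so $\mathsf aS_f=S_f(\mathsf a+f)$. The other claims are immediate. ∎

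We use two elementary estimates. First, the Schwarz–Pick lemma gives
$$|w'(x)|\le|w(x)|/|\operatorname{Im}x|,\qquad w\in\mathcal S.\tag{2.1}$$
Hence $|w|\le C|w(\mathrm i)|$ on compact sets, the sets $\{w\in\mathcal S:|w(\mathrm i)|\le M\}$ are compact, and $|w(E+\mathrm i\eta/T)|\le T|w(E+\mathrm i\eta)|$ for $T\geq1$.

Second, if $|f|\le1$ on the discs of radius $d$ about $x$ and $z$, then
$$|f'(x)|\le\frac1d,\qquad\left|\frac{\partial}{\partial z}\frac{f(x)-f(z)}{x-z}\right|\le\frac{10}{d^2}.\tag{2.2}$$
For the second bound, write the expression as $[f(x)-f(z)-f'(z)(x-z)]/(x-z)^2$. Estimate it directly if $|x-z|\ge d/2$, and by the Taylor series at $z$ otherwise.

The next lemma says that, to leading order, $D$ acts as multiplication by $w$. Fix $\hbar>0$ and $x$ with $\eta=\operatorname{Im}x>0$. For a polynomial $F=\sum c_{jk}y^j\bar y^k$, define
$$\varphi[F]=\sum c_{jk}\,\hbar^{j+k}\varphi_{j+k}(x;\underbrace{x,\ldots,x}_{j},\underbrace{\bar x,\ldots,\bar x}_{k}).$$

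**Lemma 2.2.** *Let $\mathcal W=f_0(\hbar D)f_1\cdots(\hbar D)f_b$. Suppose that the $f_i$ are holomorphic on the discs of radius $\eta/2$ about $x$ and $\bar x$, with $\prod_i\sup|f_i|\le B$. For $w\in\mathcal S$, put $y=\hbar w(x)$ and $\delta=\hbar/\eta$. Then*
$$\Big|(\mathcal WU^w)[F]-(f_0\cdots f_b)(x)\,y^bF\Big|\le CB\,\delta(|y|+\delta)^{b-1}\sum_{j+k\le b}\delta^{j+k}\big|\partial^j\bar\partial^kF\big|.$$
*Here $F$ and its derivatives are evaluated at $(y,\bar y)$, and $C$ depends only on $b$ and $\kappa$. For $b=0$ the left-hand side vanishes.*

*Proof.* By Lemma 2.1, $\mathcal WU^w=S_w\psi$, where $\psi$ is obtained by applying $\mathcal W$, with $D$ replaced by $D+w$, to the sequence $(1,0,0,\ldots)$. Since $\psi_n=0$ for $n>b$, the binomial theorem gives
$$(\mathcal WU^w)[F]=\sum_{j+k\le b}\psi[y^j\bar y^k]\,\frac{\partial^j\bar\partial^kF}{j!\,k!}.$$
Expand $\psi$ by choosing $\hbar w$ or $\hbar D$ in each factor. Choosing $\hbar w$ every time gives the main term.

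Measure the other terms in the norm $\max_n\eta^n\sup|\varphi_n|$, shrinking the radii of the discs by $\eta/(4b)$ at each step. By (2.1), a factor $\hbar w$ costs $C|y|$. By (2.2), a factor $\hbar D$ costs $C\delta$. These terms therefore have norm at most $CB\delta(|y|+\delta)^{b-1}$. Finally, $|\varphi[y^j\bar y^k]|$ is at most $\delta^{j+k}$ times the norm of $\varphi$. ∎

# 3 Uniqueness for the Microscopic Loop Equations

Let $w$ be an admissible solution of (1.1). For large $R$, set
$$\hbar=R^{-1-1/r},\qquad\tau_R=\tau R^{1/r-1},\qquad y(\zeta)=R^{-1/r}w(R\zeta).$$
By Lemma 2.1, the correlators of $Rw(R\zeta)=y(\zeta)/\hbar$ are annihilated by
$$(\hbar D)^r-\tau_R\,\hbar D-\zeta.\tag{3.1}$$
Let $y_*(\zeta)=e^{-2\pi\mathrm i/r}\zeta^{1/r}$ for $\operatorname{Im}\zeta>0$, and extend it by conjugation. For $r\in\{2,3\}$ and $\operatorname{Im}\zeta>0$, every other $r$th root of $\zeta$ lies in the open upper half plane.

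## 3.1 Concentration far from the origin

**Lemma 3.1.** *As $R\to\infty$, we have $\|y(\zeta)-y_*(\zeta)\|_{1/\hbar}\to0$, uniformly for $\zeta$ in compact subsets of $\mathbb C\setminus\mathbb R$.*

*Proof.* Take $\operatorname{Im}\zeta>0$ and $p=\lfloor1/\hbar\rfloor$. Let $q=y^r-\tau_Ry-\zeta$ and $F=q^{p-1}\bar q^{\,p}$. Since $(1+|y|)^r\le C(1+|q|)$, we have
$$|\partial^j\bar\partial^kF|\le C\sum_{i\le j+k}p^i|q|^{2p-1-i}(1+|q|)^i,\qquad j+k\le r,$$
with $C$ independent of $p$. Apply Lemma 2.2 to (3.1) and average. As $p\hbar\le1$, this gives
$$\langle|q|^{2p}\rangle\le C\hbar\,\big\langle|q|^{2p}+|q|^{2p-1-r}\big\rangle.$$
By Hölder's inequality, $\|q\|_{2p}\le C\hbar^{1/(r+1)}$ for small $\hbar$.

Since $\operatorname{Im}y\le0$, the value $y$ stays away from the other roots of $\zeta$. Hence
$$|y-y_*|\le C|y^r-\zeta|\le C(|q|+|\tau_R|).\qquad∎$$

Choose $R$ so that $1/\hbar=p$. Then (2.1) and Lemma 3.1 give $\|w(\mathrm i)\|_p\le R\|w(\mathrm iR)\|_p\le Cp$ for large $p$. The values of $w$ thus have exponential tails, so the law of $w$ is determined by $U$.

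## 3.2 Two solutions are exponentially close

Define $\varphi_n(J)=\big\langle\prod_i(y(z_i)-y_*(z_i))\big\rangle$. This includes a factor $\hbar^n$, which changes $\hbar\mathsf a$ to $\mathsf a$ and $\hbar\mathsf c$ to $\hbar^2\mathsf c$. By Lemma 2.1 and (3.1),
$$\big[(y_*+\mathsf a+\mathsf e)^r-\tau_R(y_*+\mathsf a+\mathsf e)-\zeta\big]\varphi=0,\qquad\mathsf e=\hbar(1-\kappa^{-1})\partial_\zeta+\hbar^2\kappa^{-1}\mathsf c.\tag{3.2}$$

We need to iterate (3.2) a number of times that grows faster than $R$. Supremum norms on shrinking domains lose too much for this when $r=3$, so we use weighted Taylor coefficients.

Let $|\vartheta|\le\vartheta_0:=10\pi/21$, let $\zeta_\pm=\pm\mathrm ie^{\mathrm i\vartheta}$, and let $\rho=\frac14\cos\vartheta_0$. An index $\alpha=(\pm,k)$ selects the $k$th Taylor coefficient at $\zeta_\pm$. Its degree is $|\alpha|=k+1$ and its weight is
$$v(\alpha)=v(k)=\rho^{-k}(k+1)^{-3/2}.$$
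These weights satisfy
$$v(k)\ge1,\qquad(2\rho)^{-k}\le2v(k),\qquad\sum_{j=0}^kv(j)v(k-j)\le Cv(k).\tag{3.3}$$
For $\sigma\in(0,1)$ and an integer $L\geq1$, define
$$\|\varphi\|_{(L)}=\max\left\{\frac{|\varphi_n[\alpha_0;\alpha_1,\ldots,\alpha_n]|}{\sigma^n\,v(\alpha_0)\cdots v(\alpha_n)}\;:\;n\ge0,\ \ |\alpha_0|+\cdots+|\alpha_n|\le L\right\}.$$

**Lemma 3.2.** *Let $|f|\le1$ on the discs of radius $2\rho$ about $\zeta_\pm$. With $C$ independent of $L$, $\sigma$ and $\vartheta$, every rooted sequence satisfies*
$$\|f\varphi\|_{(L)}\le C\|\varphi\|_{(L)},\qquad\|\mathsf a\varphi\|_{(L)}\le C\sigma\|\varphi\|_{(L+1)},$$
$$\|\partial_\zeta\varphi\|_{(L)}\le CL\|\varphi\|_{(L+1)},\qquad\|\mathsf c\varphi\|_{(L)}\le C\sigma^{-1}L^{5/2}\|\varphi\|_{(L+1)}.$$

*Proof.* The first two operations are convolutions of Taylor coefficients, so (3.3) applies. The third bound is immediate.

For the last bound, consider the $i$th term of $\mathsf c$, with Taylor index $k$ at the root and $j$ at $z_i$. Let $h$ denote $\varphi_{n-1}$ as a function of its root, with the other indices fixed.

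If the root and $z_i$ are expanded at the same point, then the coefficient of $\partial_z[(h(\zeta)-h(z))/(\zeta-z)]$ is $(j+1)h[k+j+2]$. This raises the total degree by one, and
$$v(k+j+2)\le\rho^{-2}L^{3/2}v(k)v(j).$$

Otherwise, the two expansion points are at distance $2$, so the Taylor coefficients of $1/(\zeta-z)$ have modulus at most $1$. By (3.3), the coefficient is then at most
$$C(j+1)v(k)v(j)\max_{|\alpha|\le k+j+2}|h[\alpha]|/v(\alpha).$$

It remains to note that the numbers $j+1$ sum over $i$ to at most $L$. ∎

**Proposition 3.1.** *Let $\Delta$ be the difference of the sequences $\varphi$ belonging to two admissible solutions of (1.1). Each fixed Taylor coefficient of $\Delta$ is $O(\exp(-cR^{16/15}))$ as $R\to\infty$, uniformly in $|\vartheta|\le\vartheta_0$.*

*Proof.* We fix $\sigma$ below. By Lemma 3.2, there is $c_\sigma>0$ such that, for large $R$,
$$\|\mathsf e\varphi\|_{(L)}\le\sigma^2\|\varphi\|_{(L+1)}\qquad\text{for }L\le L_*:=\lfloor c_\sigma\hbar^{-4/5}\rfloor.$$

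The sequence $\Delta$ satisfies (3.2). Expand the $r$th power there. The term $y_*^r$ cancels $\zeta$. Since $\mathsf a$ commutes with $y_*$, the terms with one $\mathsf a$ and no $\mathsf e$ sum to $ry_*^{r-1}\mathsf a$. Every other term of the equation contains $\tau_R$, or $\mathsf e$, or two factors $\mathsf a$. Dividing by $ry_*^{r-1}$ gives
$$\|\mathsf a\Delta\|_{(L)}\le C(\sigma^2+|\tau_R|)\,\|\Delta\|_{(L+r)},\qquad L+r\le L_*,$$
with $C$ independent of $\sigma$.

Now $\Delta_0=0$ and $\Delta$ does not depend on the root, so $\|\Delta\|_{(L+1)}=\sigma^{-1}\|\mathsf a\Delta\|_{(L)}$. Fix $\sigma$ with $C\sigma\le1/4$. For large $R$, we obtain
$$\|\Delta\|_{(L+1)}\le\tfrac12\|\Delta\|_{(L+r)},\qquad L+r\le L_*.\tag{3.4}$$

Since $L_*\le1/\hbar$, Lemma 3.1 and Cauchy's formula on circles of radius $2\rho$ give
$$\|(y-y_*)[\alpha]\|_{L_*}\le\sigma v(\alpha)$$
for all $\alpha$, once $R$ is large. Hölder's inequality then shows that $\|\Delta\|_{(L_*)}\le2$.

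Iterating (3.4) yields $\|\Delta\|_{(L)}\le C_L2^{-L_*/2}$ for each fixed $L$. Finally, $\hbar^{-4/5}\ge R^{16/15}$. ∎

## 3.3 Proof of uniqueness

Fix orders $k_i\ge0$ and signs $s_i$. Let $f(Z)$ be the difference between the two solutions of the average
$$\Big\langle\prod_{i=1}^n(w-y_*)^{(k_i)}(s_i\,\mathrm iZ)\Big\rangle.$$
This function is holomorphic for $\operatorname{Re}Z>0$. At $Z=Re^{\mathrm i\vartheta}$, it is a Taylor coefficient of $\Delta$ multiplied by a constant and a power of $R$. Hence $|f(Z)|\le C\exp(-c|Z|^{16/15})$ on the region $|\arg Z|\le\vartheta_0$, $|Z|\ge1$.

For $t>0$, the function $f(Z)\exp(tZ^{21/20})$ tends to zero at infinity in this region. The exponential has modulus $1$ on the two boundary rays, so the function is at most $Ce^t$ on the boundary. The maximum principle gives
$$|f(2)|\le C\exp\big(t(1-2^{21/20})\big).$$
Letting $t\to\infty$ shows that $f(2)=0$.

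The two solutions therefore have the same joint moments of all Taylor coefficients at $\pm2\mathrm i$. They have the same $U$ by analyticity, and the same law by §3.1. This proves the uniqueness in Theorem 1.1(i). ∎

# 4 From Moment Recursions to Local Statistics

We now work under the hypotheses of Theorem 1.2. Write $O(N^{-\infty})$ for a quantity that is smaller than every power of $1/N$. An event is *overwhelming* if it fails with probability $O(N^{-\infty})$.

## 4.1 The loop equation near the real axis

Condition (L1) concerns formal series, which need not converge. We first make it analytic. Let $K'=4K$ and $\mathcal E=\{\max_i|\lambda_i|\le K'\}$. By (L2), $\mathcal E$ fails with probability at most $4^{-N}$.

**Lemma 4.1.** *Let $\Psi=(Q_N(x,D/N)U^w)_n$. Then $\langle\Psi\chi_{\mathcal E}\rangle=O(N^{-\infty})$, uniformly when all variables are bounded and have imaginary parts of modulus at least $N^{-4/5}$.*

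*Proof.* Let $d$ bound the number of letters $x$ in a word. For each configuration, $\Psi$ is a finite sum of products of rational functions of single variables. Their finite poles lie in $\{0,\lambda_1,\ldots,\lambda_N\}$, and their pole orders at infinity total at most $d$. This description is preserved by each part of $D$.

Let $\Lambda=\max(K',\max_i|\lambda_i|)$. The function
$$H(t)=(t_0\cdots t_n)^d\,\Psi(1/t_0;1/t_1,\ldots,1/t_n)$$
is holomorphic for $|t_i|<1/\Lambda$. By (2.2), it is bounded by $CN^n$ on $|t_i|=1/(2\Lambda)$. Its homogeneous component of degree $j$ thus satisfies
$$|H_j(t)|\le CN^n\big(\Lambda/(2K')\big)^j\qquad\text{for }|t_i|\le1/(4K').$$

By (L1), $\langle H_j\chi_{\mathcal E}\rangle=-\langle H_j\chi_{\mathcal E^c}\rangle$. For $j\le N$, (L2) gives $\langle\Lambda^j\chi_{\mathcal E^c}\rangle\le4^{-N}K'^j$. For $j>N$, we use $\Lambda=K'$ on $\mathcal E$. Summing over $j$ shows that $|\langle H\chi_{\mathcal E}\rangle|\le CN^n2^{-N}$ on this polydisc.

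Now write each variable as $K'(\zeta_i+1/\zeta_i)/2$, and set $f(\zeta)=(\zeta_0\cdots\zeta_n)^d\langle\Psi\chi_{\mathcal E}\rangle$. This is holomorphic on the unit polydisc. It is at most $CN^n2^{-N}$ for $|\zeta_i|\le1/9$, and at most $(N/s)^C$ for $|\zeta_i|\le1-s$.

At the points under consideration, $c\le|\zeta_i|\le1-2s$ with $s=cN^{-4/5}$. Apply Hadamard's three circles theorem to $u\mapsto f(u\zeta)$ with radii $1/9$, $1$ and $1+s$. It gives $|f(\zeta)|\le N^C\exp(-cN^{1/5})$. ∎

We condition on $\mathcal E$ for the rest of this section.

## 4.2 Tracking the physical branch

Let $y(x)=w(x)/N$.

**Lemma 4.2.** *For every small $\rho>0$, the event $|y(x_N+\mathrm i\ell)-y_0|<\rho$ is overwhelming.*

*Proof.* **Step 1: the resolvent lies near the curve.** Let $b$ bound the number of letters $y$ in a word, and put $M=N^{1/(10b)}$. Take $x$ bounded, with $\operatorname{Im}x\ge N^{-4/5}$, and away from zero if $x^{-1}$ occurs. Suppose that the event $|y(x)|\le CM$ is overwhelming.

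Put $q=\bar Q_N(x,y(x))$. Apply Lemmas 2.2 and 4.1 with $\hbar=1/N$ and $F=q^{p-1}\bar q^{\,p}$, for fixed $p>b$. The $y$-derivatives of $\bar Q_N$ are $O(M^b)$, so
$$\langle|q|^{2p}\rangle\le C_p\sum_{i=0}^b(\delta M^b)^{i+1}\langle|q|^{2p-1-i}\rangle+O(N^{-\infty}).$$
As $\delta M^b\le N^{-1/10}$, Hölder's inequality gives $\|q\|_{2p}\le C_pN^{-1/10}$.

Hence the event $|q|\le N^{-1/20}$ is overwhelming. The function $q$ is $N^C$-Lipschitz in $x$. A union bound therefore makes $|q|\le2N^{-1/20}$ overwhelming simultaneously along any segment on which the supposition holds uniformly.

**Step 2: the global law.** On the segment $[\mathrm i,2\mathrm i]$ we have $|y|\le1$, so Step 1 applies. The Stieltjes transforms of probability measures on $[-K',K']$ form a compact set. Any limit of functions $y$ obeying the bound of Step 1 on this segment satisfies $Q(x,y(x))=0$, and so equals $y_{\rm ph}$ by (L3).

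Thus $y_{\rm ph}$ is such a Stieltjes transform. For any compact subset of the upper half plane and any fixed tolerance, the event that $y$ is within that tolerance of $y_{\rm ph}$ is overwhelming.

**Step 3: descending to scale $\ell$.** The zero $y_0$ of $Q(x_0,\cdot)$ is isolated. For small $\rho$, we can therefore choose $\eta_0>0$ so that $|y_{\rm ph}(x_0+\mathrm i\eta_0)-y_0|<\rho/2$ and, for large $N$,
$$|\bar Q_N(x,y)|\ge c\qquad\text{when }|x-x_0|\le2\eta_0,\ \ |y-y_0|=\rho.\tag{4.1}$$
By Step 2, the event $|y(x_N+\mathrm i\eta)-y_0|<\rho$ is overwhelming at $\eta=\eta_0$.

Suppose it is overwhelming at $\eta=\eta_1$. By (2.1), Step 1 applies on the segment $\max(\ell,\eta_1/M)\le\eta\le\eta_1$. By (4.1), the continuous function $y$ cannot meet the circle $|y-y_0|=\rho$ along this segment. The event is thus overwhelming at its lower end. A bounded number of such steps reaches $\eta=\ell$. ∎

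## 4.3 Passing to the limit

Let $\varepsilon=1/(N\ell)$, so that $\ell=g\varepsilon^r$, and define
$$w_N(\xi)=\frac{y(x_N+\ell\xi)-y_N}{\varepsilon}\in\mathcal S.$$
Its measure is $\sum_i\delta_{(\lambda_i-x_N)/\ell}$. By Lemmas 2.1 and 4.1, the correlators of $w_N$ are annihilated by $Q_N(x_N+\ell\xi,y_N+\varepsilon D)$, up to locally uniform errors $O(N^{-\infty})$.

Expand each word about $(x_N,y_N)$. The terms that involve only $D$, or only $\xi$, do not depend on the order of the letters. By the choice of $(x_N,y_N)$,
$$\frac{Q_N(x_N+\ell\xi,y_N+\varepsilon D)}{\ell\,\partial_x\bar Q_N(x_N,y_N)}=\xi+\tau_ND-(1+o(1))D^r+\mathcal R_N.\tag{4.2}$$
The remainder $\mathcal R_N$ is a sum of boundedly many words of the type in Lemma 2.2. A word with $b$ letters $D$ has $B=O(\varepsilon^{\max(1,b-r)})$ on compact sets. Indeed, the words are of three kinds:

- pure powers $D^b$ with $b>r$, whose coefficients are $O(\varepsilon^{b-r})$;
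- mixed words, which carry a factor $O(\ell)$ before the division and so are $O(\varepsilon^b)$;
- a function of $\xi$ alone, which is $O(\ell)$.

Apply Lemma 2.2 to (4.2) at $\xi=\mathrm i$, with $\hbar=1$ and $F=y^p\bar y^{\,p+r}$. Write $T=|w_N(\mathrm i)|$. By Lemma 4.2, the event $\varepsilon T\le2\rho$ is overwhelming, and $T\le N^C$ always.

On that event, the main terms from $\mathcal R_N$ are at most $C(\rho+\varepsilon)(1+T)^rT^{2p+r}$, with $C$ independent of $\rho$ and $p$. All error terms are at most $C_p(1+T)^{2p+2r-1}$. For $\rho$ small, the contribution of $D^r$ dominates, and
$$\langle T^{2p+2r}\rangle\le C_p\big\langle(1+T)^{2p+2r-1}\big\rangle.$$
Hence every moment of $T$ is bounded uniformly in $N$.

By (2.1), the sequence $w_N$ is tight in $\mathcal S$. Along any convergent subsequence, the correlators converge locally uniformly and the limit is admissible. By (2.2) and (4.2), the limit satisfies (1.1). Section 3 shows that all subsequential limits coincide. The limiting measure is a point process, since it is a vague limit of counting measures. This proves Theorem 1.2.

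The same argument without $\mathcal R_N$, for which Lemma 4.2 is not needed, proves Theorem 1.1(ii). ∎

# 5 Loop Equations for Matrix Products

## 5.1 Ensembles with factorised Jack moments

Let $P_\mu$ be the Jack symmetric function with parameter $1/\kappa$, and let $p_k$ be the power sums. Let $\Phi_N,A_N,B_N$ be real polynomials of bounded degree with convergent coefficients, such that $A_N(0)=0$ and $B_N(0)=1$. Write
$$R_N(s)=A_N(s)/B_N(s)=\sum_{k\ge1}r_ks^k.$$

**Proposition 5.1.** *Suppose that, for every partition $\mu$,*
$$\langle P_\mu(\lambda)\rangle=P_\mu\big|_{p_k=Nr_k}\prod_{(i,j)\in\mu}\Phi_N\!\left(\frac{j-1-\kappa(i-1)}{\kappa N}\right).\tag{5.1}$$
*Then the ensemble has the closed loop equation*
$$Q_N=B_N(s)\,u-A_N(s),\qquad u=xy-1,\qquad s=x^{-1}\Phi_N(u).$$

*Proof.* **Condition (L1).** In auxiliary variables $t_1,\ldots,t_L$, set
$$Z=\Big\langle\exp\Big(\kappa\sum_k\frac{p_k(t)p_k(\lambda)}k\Big)\Big\rangle,\qquad Z_0=\exp\Big(\kappa N\sum_k\frac{r_kp_k(t)}k\Big),$$
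$$Y=\frac1{\kappa N}\Big(t_1\frac{\partial}{\partial t_1}+\kappa\sum_{j>1}\frac{t_j}{t_1-t_j}(1-s_{1j})\Big),$$
where $s_{1j}$ exchanges $t_1$ and $t_j$. Since $Z_0$ is symmetric, $[B_N(t_1)Y-A_N(t_1)]Z_0=0$.

The non-symmetric Jack polynomials $E_\eta$ form a basis of the polynomials in $t$, with the following properties [1], [13]:

1. $\kappa N\,YE_\eta=(\eta_1-\kappa\#\{j:\eta_j>\eta_1\})E_\eta$.
2. As $\eta$ runs over the rearrangements of $\mu$, the $E_\eta$ span a space that is stable under permutations and contains $P_\mu(t)$.
3. $t_1E_\eta$ equals $E_{(\eta_2,\ldots,\eta_L,\eta_1+1)}$ with its variables permuted.

Let $\mathcal G$ act on the space in property 2 as multiplication by the product in (5.1). The Cauchy identity gives $Z=\mathcal GZ_0$, and $\mathcal G$ commutes with $Y$.

The eigenvalue in property 1 equals $j-1-\kappa(i-1)$ for the box $(i,j)$ that is added in property 3. Hence $\mathcal Gt_1=t_1\Phi_N(Y)\mathcal G$, and so
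$$\big[B_N(t_1\Phi_N(Y))\,Y-A_N(t_1\Phi_N(Y))\big]Z=0.\tag{5.2}$$

We now translate (5.2) into rooted sequences. Define a linear map $\Theta$ on formal rooted sequences by
$$x^{-k}\prod_{i=1}^nz_i^{-k_i-1}\longmapsto\frac{t_1^k}{n!}\prod_{i=1}^n\frac{\kappa\,p_{k_i}(t)}{k_i},\qquad k\ge0,\ k_i\ge1.$$
Then $U^\circ=S_{-N/x}U$ satisfies $\Theta U^\circ=Z$. On an element $t_1^kf(p)$, the three parts $\kappa x\mathsf a$, $(\kappa-1)x\partial_x$ and $x\mathsf c$ of $\kappa xD$ respectively produce
$$t_1^k\sum_{j\ge1}jt_1^j\frac{\partial f}{\partial p_j},\qquad(1-\kappa)k\,t_1^kf,\qquad\kappa\sum_{j=1}^kt_1^{k-j}p_j\,f.$$
Their sum is $\kappa NY(t_1^kf)$. Thus $\Theta$ carries $xD/N$ to $Y$ and $x^{-1}$ to $t_1$.

A rooted sequence is zero if its image under $\Theta$ vanishes for every $L$. Moreover, Lemma 2.1 gives $(xD/N-1)S_{N/x}=S_{N/x}\,xD/N$. Therefore (5.2) implies (L1).

**Condition (L2).** Let $h_k(\lambda)$ be the coefficient of $t^k$ in $\prod_i(1-t\lambda_i)^{-\kappa}$. It is a multiple of $P_{(k)}$. It also equals $\mathbb E(\sum_i\gamma_i\lambda_i)^k/k!$, where the $\gamma_i$ are independent $\mathrm{Gamma}(\kappa,1)$ variables.

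Take $k$ even, and replace the variable $\gamma$ that multiplies the largest $|\lambda_i|$ by an independent copy $\gamma'$. The triangle inequality and the bound $\mathbb E(\gamma-\gamma')^k\ge c^kk!$ give
$$\max_i|\lambda_i|^k\le C^kh_k(\lambda).$$
By Cauchy's estimate, $h_k$ specialised at $p_j=Nr_j$ has modulus at most $C^ke^{CN}$. For $k=2N$, the product in (5.1) is at most $C^k$ in modulus. This proves (L2).

**Condition (L3).** As a polynomial in $1/x$ and $u$, we have $Q=u+O(1/x)$. The implicit function theorem gives exactly one branch with $u\to0$. ∎

## 5.2 Products for general $\beta$

For $a\in\mathbb R^M$, define a random vector $\mathcal T_na\in\mathbb R^n$ as follows. Start with $\lambda=0\in\mathbb R^n$. For $l=1,\ldots,M$ in turn, replace $\lambda$ by the spectrum of $\operatorname{diag}(\lambda)+a_lvv^T$, where the $v_i^2$ are fresh independent $\mathrm{Gamma}(\kappa,1)$ variables.

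For $\beta=1,2,4$, rotational invariance shows that $\mathcal T_na$ has the law of the spectrum of $G^\dagger\operatorname{diag}(a)G$. For all $\beta$, we therefore define the spectrum of (1.2) by applying $(\kappa N)^{-m}\mathcal T_{N_m}\cdots\mathcal T_{N_1}$ to the spectrum of $A$.

For positive $a$ and $M\le n$, the vector $\mathcal T_na$ is the $\beta$-Wishart ensemble with covariance $a$, padded with zeros. Its density is given in [8], [10]. Integrating $P_\mu$ against that density with the Laplace transform formula of [1] gives
$$\langle P_\mu(\mathcal T_na)\rangle=P_\mu(a)\prod_{(i,j)\in\mu}\big(\kappa n+j-1-\kappa(i-1)\big).\tag{5.3}$$

This identity extends to all real $a$ and all $n$, because both sides are polynomials in $a$ and $n$. Indeed, the power sums after an update are polynomials in $a_l$, the old power sums, and the sums $\sum_iv_i^2\lambda_i^k$. Given $\lambda$, the joint cumulants of the latter are multiples of power sums, with $p_0=n$.

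*Proof of Theorem 1.3.* For deterministic $A$, iterating (5.3) gives (5.1) with
$$\Phi_N(u)=\prod_{j=1}^m\Big(\frac{N_j}N+u\Big),\qquad R_N(s)=\sum_l\frac{M_l}N\frac{a_ls}{1-a_ls}.$$
For the Gaussian ensemble $A$, Okounkov's formula [16] states that (5.1) holds with $\Phi_N(u)=N_0/N+u$ and $R_N(s)=s^2$. By (5.3), the Hermitised product then satisfies (5.1) with $\Phi_N(u)=\prod_{j=0}^m(N_j/N+u)$ and $R_N(s)=s^2$. Proposition 5.1 applies in both cases.

Now consider the Hermitised product with $N_j-N$ bounded. Its spectral curve is $xy-1-x^{2m}y^{2m+2}=0$, with parametrisation
$$x=\frac{(1+s^2)^{m+1}}s,\qquad y=\frac{1+s^2}x.$$
The physical branch corresponds to small $s$. As $s$ increases from $0$ to $(2m+1)^{-1/2}$, the value of $x$ decreases from $+\infty$ to $x_0$. The physical branch thus reaches the point $(x_0,y_0)$ with $x_0y_0=(2m+2)/(2m+1)$. There,
$$\partial_yQ=0,\qquad\partial_xQ=\frac2{(2m+1)x_0},\qquad\partial_y^2Q=-\frac{2m+2}{y_0^2}.$$
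This is a ramification point of order $2$, with $g=(2m+1)^3x_0^3/(8(m+1))$. Since $x_N-x_0=O(1/N)=o(\ell)$, Theorem 1.2 gives the stated limit. ∎

## 5.3 Existence and identification of the limits

It remains to exhibit one ensemble for each $(\beta,r,\tau)$ in Theorem 1.1(i). Section 4 then produces a solution of (1.1).

For $r=2$, take $m=0$ above. This is the Gaussian $\beta$ ensemble, whose edge limit is the Airy$_\beta$ process [18].

For $r=3$, take $m=1$. Let $A$ have the eigenvalue $2+3\tau/\sqrt{2N}$ with multiplicity $\lfloor N/6\rfloor$, and the eigenvalue $1/2$ with multiplicity $\lfloor N/3\rfloor$. Here $s=y$, so the curve $\bar Q_N=0$ is the graph of
$$f_N(y)=\frac1y+\sum_l\frac{M_l}N\frac{a_l}{1-a_ly}.$$
The limiting curve is
$$x=\frac1y+\frac1{3(1-2y)}+\frac1{3(2-y)}=1+\frac{2(y-1)^3}{y(2y-1)(2-y)}.$$
All three branches tend to $1$ as $x\to1$. Hence $(1,1)$ is a ramification point of order $3$, with $g=2$.

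The implicit function theorem gives $y_N=1+O(N^{-1/2})$. Therefore
$$f_N'(y_N)=-\frac23\cdot\frac{3\tau}{\sqrt{2N}}+O(1/N),\qquad\tau_N=-\sqrt{N/2}\,f_N'(y_N)\to\tau.$$

For $\beta=2$, this ensemble is a complex correlated Wishart matrix. Hachem, Hardy and Najim [12] show that its rescaled kernel converges locally uniformly to the Pearcey kernel with this parameter $\tau$. Their scale is $\ell(1+o(1))$. Their centre is the value of $f_N$ at its inflection point, which differs from $x_N$ by $O(1/N)$. This identifies $\mathcal P_{2,3,\tau}$ and completes the proof of Theorem 1.1. ∎

# 6 Concluding Remarks and Outlook

Equation (1.1) was never assumed to come from particles. Theorem 1.1 shows that the equation, together with the sign of $\operatorname{Im}w$, forces the measure of $w$ to be atomic with integer masses.

Our method does not reach the bulk or the hard edges. Their scales are $1/N$ or smaller, where Lemma 4.1 gives no information. In addition, the analogue of $1/\hbar$ grows at most linearly in $R$ there, which is too slow for the argument of §3.3.

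Theorem 1.2 concerns vague convergence, so it does not by itself exclude outlying eigenvalues. It also requires the loop equation to close with deterministic coefficients. For models in which it does not, such as matrix models with general potentials, Theorem 1.1(ii) reduces cusp universality to verifying one cubic hierarchy approximately.
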